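\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ind}{ind}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\St}{\widetilde{S}}
\newcommand{\ft}{\tilde{f}}
\newcommand{\Ofr}{\Omega^{\mathrm{fr}}}

\title{Holomorphic disks, framed bordism, and symplectic isotopy in quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

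\begin{document}

\begin{abstract}
We show that the complex quadric of complex dimension $12$ has a symplectomorphism that is isotopic to the identity smoothly but not symplectically. The same holds in infinitely many even dimensions, and the number of such symplectic mapping classes is unbounded. We also find Hamiltonian loops on quadrics that are not homotopic to loops of isometries. The examples come from Dehn twists along reparameterizations of the real sphere. We detect them by showing that the lines meeting a family of Lagrangian spheres form the framed boundary of a moduli space of disks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov~\cite{Gromov} proved that the symplectomorphism groups of the projective plane and of the quadric surface retract onto the groups of K\"ahler isometries. In particular, on these manifolds a symplectomorphism that is smoothly isotopic to the identity is Hamiltonian. Seidel~\cite{Seidel} showed that squared Dehn twists violate the last property on many other surfaces. It is natural to ask whether the property survives on the higher dimensional analogs of Gromov's examples, the coadjoint orbits of compact Lie groups.

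We answer this question negatively for quadrics. We know of no earlier counterexample on a coadjoint orbit. The maps we use are due to Dimitroglou Rizell and Evans~\cite{DE}. They observed that a Dehn twist depends on a parameterization of the Lagrangian sphere, and proved that the dependence is essential in the compactly supported symplectomorphism group of $T^*S^n$. Their proof builds on the work of Abouzaid~\cite{Abouzaid}, who introduced the idea of obstructing exotic Lagrangian spheres by making a moduli space into a framed null-bordism. For later results on bordism classes and monodromy of exact or relatively exact Lagrangians, see~\cite{Porcelli,PS,AG}.

A mapping class that is essential in $T^*S^n$ may well become trivial in the quadric, as happens to the squared Dehn twist when $n=2$. So an obstruction is needed that takes account of holomorphic spheres. We obtain one from the stratum of the moduli space of disks where the boundary circle shrinks to a point. This stratum is described in~\cite[Proposition 8.10.6]{FOOO} and~\cite[Proposition 2.11]{ST}, and the resulting identity between disk and sphere integrals is~\cite[Proposition 2.5]{ST}. We refine the minimal area case of that identity to framed bordism. All curves that occur are simple, so virtual techniques are not needed.

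\subsection{Setting}

Throughout, $n\ge 6$ is even. Let
\[
X=\{z_0^2+\cdots+z_n^2=z_{n+1}^2\}\subset \C P^{n+1},
\]
and let $\omega$ be the Fubini-Study form, normalized so that lines have area $1$. The real locus $S\subset X$ is a Lagrangian sphere, which we identify with $S^n$ by $x\mapsto[x:1]$. Since $X$ is simply connected, $\Ham(X)$ is the identity component of $\Symp(X)$. Set
\[
K_n:=\ker\big(\pi_0\Symp(X)\longrightarrow\pi_0\Diff(X)\big).
\]

Let $\Theta_m$ be the group of oriented homotopy $m$-spheres, and let $bP_{m+1}$ be the subgroup of those that bound parallelizable manifolds. Write $\coker J_m$ for the quotient of the framed bordism group $\Ofr_m$ by the image of the $J$-homomorphism. By~\cite{KM}, the framed bordism class embeds $\Theta_m/bP_{m+1}$ in $\coker J_m$ with index at most $2$, and $bP_{m+1}=0$ for $m$ even.

Recall that $\Diff^+(S^n)\simeq SO(n+1)\times\Diff_\partial(D^n)$. For $k=0,1$, the Gromoll homomorphism
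\[
\Gamma:\pi_k\Diff^+(S^n)\longrightarrow\Theta_{n+k+1}
\]
vanishes on the first factor. On the second, it regards a $k$-parameter family as a diffeomorphism of $D^{n+k}$ and forms the associated twisted sphere. It is surjective by the theorems of Smale and Cerf~\cite{Cerf}. Conjugation by an orientation reversing isometry changes the sign of $\Gamma$. With a suitable orientation, the $S^n$-bundle over $S^{k+1}$ clutched by $\chi\in\pi_k\Diff_\partial(D^n)$ has total space $(S^{k+1}\times S^n)\#\Gamma(\chi)$.

\subsection{Statement of results}

\begin{thm}\label{thm:pi0}
A subgroup of $K_n$ surjects onto the odd torsion part of $\coker J_{n+1}$.
\end{thm}

The identity component of the isometry group of $X$ is $PSO(n+2)$. Its fundamental group has order $4$ and injects into $\pi_1\Ham(X)$ by a theorem of McDuff and Tolman~\cite{MT}.

\begin{thm}\label{thm:pi1}
Suppose an odd prime $p$ divides the order of $\Theta_{n+2}$. Then $\pi_1\Ham(X)$ contains an element whose order is infinite or divisible by $p$. In particular, the map $\pi_1PSO(n+2)\to\pi_1\Ham(X)$ is not surjective.
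\end{thm}

\begin{ex}
For each odd prime $p$, the classes $\beta_1\in\coker J_{2p^2-2p-2}$ and $\alpha_1\beta_1\in\coker J_{2p^2-5}$ have order $p$. See~\cite[Section 4.4]{Ravenel}. So, $K_n$ has at least $p$ elements when $n=2p^2-6$, and Theorem~\ref{thm:pi1} applies when $n=2p^2-2p-4$. Taking $p=3$, we find that $K_{12}\neq 1$ and that the quadric of complex dimension $8$ has a Hamiltonian loop not homotopic to a loop of isometries.
\end{ex}

Both theorems follow from a restriction on Lagrangian monodromy. Let $\cL$ be the space of oriented Lagrangian submanifolds of $X$ diffeomorphic to $S^n$, based at $S$. The Lagrangian embeddings $S^n\to X$ form a principal $\Diff^+(S^n)$-bundle over $\cL$. Composing its connecting map with $\Gamma$ gives a homomorphism
\[
\sigma:\pi_{k+1}(\cL)\longrightarrow\Theta_{n+k+1}.
\]

\begin{thm}\label{thm:mon}
For $k=0,1$ and every $\alpha\in\pi_{k+1}(\cL)$, we have $8\,\sigma(\alpha)\in bP_{n+k+2}$.
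\end{thm}

\begin{rem}
We obtain no information on reparameterizations by spheres in $bP_{n+k+2}$. The method does not address projective spaces or quadrics of odd dimension.
\end{rem}

\subsection{Outline}

Section~\ref{sec:mod} defines a homomorphism of framed bordism groups using lines, and proves that it vanishes on families of Lagrangian spheres with trivial Gauss map. Section~\ref{sec:fam} uses complex conjugation to reduce an arbitrary family to one of this kind, and ends with the proof of Theorem~\ref{thm:mon}. Section~\ref{sec:twist} treats Dehn twists and proves Theorems~\ref{thm:pi0} and~\ref{thm:pi1}.

\subsection{Notation}

A framing always means a stable framing, and $\Ofr_*(Y)$ is the framed bordism group of a space $Y$. Virtual vector bundles are written additively. We write $H$ for the restriction of $\mathcal{O}(1)$ to $X$, and $H^j$ for its $j$th tensor power. Almost complex structures are $\omega$-tame.

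\section{Moduli spaces}\label{sec:mod}

\subsection{Formulation}

\subsubsection{The tangent bundle}
Let $\Xt\subset\C^{n+2}$ be the set of unit vectors $z$ with $[z]\in X$. A lift of a map $f:B\to X$ to $\Xt$ trivializes $f^*H$. For $z\in\Xt$, put $z'=(\bar z_0,\ldots,\bar z_n,-\bar z_{n+1})$. The vectors $z,z'$ are orthonormal, and their orthogonal complement projects isomorphically onto $T_{[z]}X$. Thus we have
\begin{equation}\label{eq:triv}
T_{[z]}X\oplus\C^2\simeq\C^{n+2}.
\end{equation}
This isomorphism commutes with complex conjugation. If $z$ is real, it carries $T_{[z]}S\oplus\R^2$ to $\R^{n+2}$. It descends to an isomorphism of bundles on $X$,
\begin{equation}\label{eq:theta}
\vartheta:E:=TX\oplus\C\oplus H^2\longrightarrow H^{\oplus(n+2)}.
\end{equation}
We may add a trivial bundle to both sides without changing the notation.

\subsubsection{Families}
Let $P=S^{k+1}$ with $k\in\{0,1\}$, and let $\{L_t\}_{t\in P}$ be a smooth family in $\cL$. Set
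\[
T:=\{(t,x)\mid x\in L_t\}\subset P\times X,
\]
and let $f:T\to X$ be the projection. Denote by $TL$ the vertical tangent bundle of $T\to P$. Given a lift $\ft:T\to\Xt$, isomorphism~\eqref{eq:triv} makes $TL\oplus\R^2$ a Lagrangian subbundle of $\C^{n+2}$. We thus obtain the stable \emph{Gauss map} $\gamma:T\to U/O$.

\subsubsection{The line homomorphism}
Fix a smooth conic $C\subset X$.

\begin{prop}\label{prop:psi}
For $d\le 2n-4$, the moduli spaces of lines meeting $C$ define a homomorphism
\[
\Psi:\Ofr_d(\Xt)\longrightarrow\Ofr_d
\]
such that $\Psi(x\cdot[pt])=\pm2x$ for all $x\in\Ofr_d$.
\end{prop}

Note that $\dim T\le n+2\le 2n-4$.

\begin{prop}\label{prop:bound}
Suppose $f(T)\cap C=\emptyset$ and $\gamma$ is null-homotopic. Then $T$ has a framing for which $\Psi[T,\ft]=0$.
\end{prop}

Informally, $\Psi$ replaces a cycle by the set of lines joining it to $C$. A general point is joined to $C$ by two lines, which accounts for the factor $2$. A line meeting a Lagrangian can be opened up to a disk with a small boundary circle. Disks of area $1$ have no other way to degenerate, so they form a null-bordism of the space of such lines. Propositions~\ref{prop:psi} and~\ref{prop:bound} are proved in Sections~\ref{ssec:spheres} and~\ref{ssec:disks} respectively.

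\subsection{Operators of rank one}\label{ssec:rank1}

To treat spheres and disks together, set
\[
\Sigma_s:=\{z\in\C P^1\mid |z|^2\ge s\},\qquad \partial\Sigma_s:=\{|z|^2=s\},\qquad s\ge 0.
\]
So, $\Sigma_s$ is a disk centered at $\infty$ when $s>0$, whereas $\Sigma_0=\C P^1$ and $\partial\Sigma_0=\{0\}$. Let $u:\Sigma_s\to X$ be a smooth map. Suppose $u^*H$ is trivialized along $\partial\Sigma_s$ and has relative degree $1$. A connection on $H$ determines an operator $\bar\partial$ on the sections of $u^*H^j$ that are real along $\partial\Sigma_s$. Denote its kernel by $V_j$.

\begin{lm}\label{lm:rank1}
For $j=0,1,2$, the operator $\bar\partial$ is surjective. There are isomorphisms
\[
V_0\simeq\R,\qquad V_1\simeq H_{u(\infty)}\oplus\R,\qquad V_2\simeq H^2_{u(\infty)}\oplus H_{u(\infty)}\oplus\R,
\]
which are invariant under the reparameterizations $z\mapsto az$ for $a\in\C^*$, and are given by the same formulas for all $s\ge0$.
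\end{lm}

\begin{proof}
Send $\xi\in V_j$ to its $(j-1)$-jet at $\infty$ together with its mean value over $\partial\Sigma_s$. A nonzero $\xi$ has $j$ zeros in total, where boundary zeros of a disk count with weight $1/2$. If $\xi$ vanishes to order $j$ at $\infty$, it therefore has constant sign on $\partial\Sigma_s$, and its mean is nonzero. So the map is injective. Its target has dimension $2j+1$, which is the index. Hence it is an isomorphism and $\bar\partial$ is surjective.

The element of $V_1$ that vanishes at $\infty$ and has mean $1$ has a simple zero at $\infty$. Its derivative trivializes $T^*_\infty\Sigma_s\otimes H_{u(\infty)}$. Using this trivialization and the connection, we identify the $1$-jets of $u^*H^2$ at $\infty$ with $H^2_{u(\infty)}\oplus H_{u(\infty)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:psi}}\label{ssec:spheres}

Let $B$ be a compact framed manifold with a map $\ft:B\to\Xt$ whose projection $f$ to $X$ misses $C$. Choose almost complex structures $\{J_b\}_{b\in B}$ and set
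\[
\N(B):=\left\{(b,u)\;\middle|\;
\begin{array}{l}
u:\C P^1\to X\text{ is $J_b$-holomorphic of area }1,\\
u(0)=f(b),\quad u(\infty)\in C
\end{array}\right\}\Big/\,\C^*.
\]
Spheres of area $1$ are simple and cannot split into two nonconstant components. The marked points cannot collide, since $f(B)\cap C=\emptyset$. Thus for generic $J_b$, the space $\N(B)$ is a compact manifold~\cite[Chapters 3 and 5]{MS}. Its boundary is $\N(\partial B)$. Since a line has Chern number $n$, its dimension is $\dim B$. Let $ev:\N(B)\to C$ be evaluation at $\infty$, and let $\nu$ be the normal bundle of $C$.

We construct a framing of $\N(B)$. Let $D_u$ be the linearized Cauchy-Riemann operator. Linearizing the defining conditions gives an isomorphism of virtual bundles
\[
T\N(B)+\R^2\simeq TB+\ind(D_u)-f^*TX-ev^*\nu,
\]
where $\R^2$ is the Lie algebra of $\C^*$. The lift $\ft$ and~\eqref{eq:triv} trivialize $E$ at $u(0)$. Let $\cI$ be the index bundle of $D_u\oplus\bar\partial\oplus\bar\partial$ acting on the sections of $u^*E$ with real value at $0$. Imposing this condition subtracts the trivial bundle $i\R^{n+2}$ from the index, and similarly for $V_0$ and $V_2$. Trivializing $f^*TX$ by~\eqref{eq:triv}, we obtain
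\begin{equation}\label{eq:TN}
T\N(B)+\R^2\simeq (TB-\R^n)+\cI-V_0-V_2-ev^*\nu.
\end{equation}
Through $\vartheta$, the bundle $u^*E$ carries a second operator, namely $\bar\partial$ on $u^*H^{\oplus(n+2)}$. Linear interpolation between the two operators gives
\begin{equation}\label{eq:I}
\cI\simeq V_1^{\oplus(n+2)}.
\end{equation}
By Lemma~\ref{lm:rank1}, the right side of~\eqref{eq:TN} is now a combination of $TB$, trivial bundles, and pull-backs by $ev$ of $H$, $H^2$, and $\nu$. The last three have even degree on $C\simeq S^2$, so they are stably trivial as real bundles. Fix stable trivializations of them on $C$. This completes the construction of the framing. We may allow the connection and $\vartheta$ to depend on $b$, and deforming them changes the framing by a homotopy.

Since $C$ has codimension $2n-2$, maps of manifolds of dimension at most $2n-3$ generically miss it. Applying the construction to closed manifolds and to bordisms, we see that $\Psi[B,\ft]:=[\N(B)]$ is well defined for $d\le2n-4$.

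If $\ft$ is constant, take $J_b$ to be the standard complex structure. Then $\N(B)=B\times\N(pt)$ with the product framing. The lines through a general point of $X$ sweep out the tangent hyperplane section, which meets $C$ transversely in two points. These lines are regular because $X$ is homogeneous. Apart from constant summands, all the identifications above are complex linear. So the framing induces the complex orientation up to an overall sign, and the two points have the same sign. This proves Proposition~\ref{prop:psi}.\qed

\subsection{Proof of Proposition~\ref{prop:bound}}\label{ssec:disks}

\subsubsection{Choices}
Give the bundle $T\to P$ a real analytic structure. Its fiberwise complexification can be identified smoothly with a neighborhood of the zero section in $TL$. Embed this neighborhood in $P\times X$ by $(t,x,v)\mapsto(t,\exp_x(iv))$. We obtain integrable complex structures near the $L_t$, depending smoothly on $t$, for which $L_t$ is locally $\R^n\subset\C^n$. They agree with the standard structure along $L_t$, so they are tame on a small neighborhood, which we take disjoint from $C$. Extend them to almost complex structures $J_t$ on $X$.

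A null-homotopy of $\gamma$ deforms $\vartheta$, as an isomorphism of bundles on $P\times X$, to one that carries $TL\oplus\R^2$ to $\R^{n+2}$ along $T$. Here $H$ is trivialized by $\ft$. This frames $TL$, and together with a framing of $P$ it frames $T$. By approximation, we may assume the framing of $TL$ is real analytic on each fiber. It then extends to a holomorphic trivialization of $TX\oplus\C^2$ near $L_t$. Extend the trivialization of $H$ to a neighborhood of $L_t$, and choose connections on $H$ that are trivial there. After a further deformation, $\vartheta$ is the identity near $L_t$ with respect to these trivializations.

\subsubsection{The null-bordism}
Let $\cZ$ be the set of triples $(t,s,u)$ with $t\in P$ and $s\ge0$, where $u:\Sigma_s\to X$ is $J_t$-holomorphic of area $1$ and
\[
u(\partial\Sigma_s)\subset L_t,\qquad u(\infty)\in C.
\]
The group $\C^*$ acts by replacing $u(z)$ with $u(az)$ and $s$ with $s/|a|^2$. Give $\M:=\cZ/\C^*$ the Gromov topology. The locus $s=0$ in $\M$ is $\N(T)$.

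\begin{lm}\label{lm:compact}
The space $\M$ is compact.
\end{lm}

\begin{proof}
Since $L_t$ is simply connected, all disks and spheres have integer area. So a Gromov limit~\cite{Frauenfelder} of elements of $\M$ has exactly one nonconstant component. The interior marked point maps to $C$, so it cannot lie on a constant component that maps to $L_t$. Hence the limit is either a disk with an interior marked point, or a marked sphere attached to a constant disk. These are the points of $\M$ with $s>0$ and $s=0$ respectively.
\end{proof}

The curves in $\cZ$ have minimal area, so they are simple. For disks this follows from Lazzarini's decomposition theorem~\cite{Lazzarini}. In particular, $\C^*$ acts freely. Every curve meets $C$, so it has injective points outside the neighborhood where $J_t$ was prescribed. For a generic extension $J_t$, the loci $s>0$ and $s=0$ are therefore both cut out transversely. We fix such an extension.

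\begin{lm}\label{lm:collar}
The space $\M$ is a smooth manifold with boundary $\N(T)$. The framing of $\N(T)$ from Section~\ref{ssec:spheres} extends over $\M$.
\end{lm}

\begin{proof}
Consider a point $(t_0,0,u_0)\in\cZ$. Choose holomorphic coordinates around $u_0(0)$, depending smoothly on $t$, in which $L_t=\R^n$. Choose $\rho>0$ so that $u_0$ maps $\{|z|\le2\rho\}$ into the coordinate neighborhood. For $0\le s<\rho^2$, divide $\Sigma_s$ into the disk $\Delta=\{|z|\ge\rho\}$ and the neck $\{s\le|z|^2\le\rho^2\}$. The holomorphic maps from the neck to $\C^n$ that are real on $\partial\Sigma_s$ are exactly
\begin{equation}\label{eq:laurent}
a_0+\sum_{j\ge1}\big(a_jz^j+\bar a_js^jz^{-j}\big),\qquad a_0\in\R^n.
\end{equation}
This holds also for $s=0$. Let $u$ be a $J_t$-holomorphic map on $\Delta$ close to $u_0|_\Delta$, and let $\hat u_j$ be the Fourier coefficients of $u|_{\partial\Delta}$. By~\eqref{eq:laurent}, for small $s$ the map $u$ extends to $\Sigma_s$, with the neck in the coordinate neighborhood and $\partial\Sigma_s$ mapped to $L_t$, if and only if
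\begin{equation}\label{eq:bc}
\operatorname{Im}\hat u_0=0,\qquad \hat u_{-j}=(s/\rho^2)^j\,\overline{\hat u_j},\quad j\ge1.
\end{equation}
By the definition of Gromov convergence, every point of $\M$ near $[t_0,0,u_0]$ has a representative of this form.

Regard the Cauchy-Riemann equation, the constraint $u(\infty)\in C$, and~\eqref{eq:bc}, as equations for $(t,s,u)$ with $u\in W^{2,2}(\Delta,X)$. At $s=0$, condition~\eqref{eq:bc} is a spectral boundary condition for $\bar\partial$ on $\Delta$, so the linearization is Fredholm. It has the same kernel and cokernel as the linearized problem on the sphere, so it is surjective. The terms of~\eqref{eq:bc} involving $s$ define a smoothing operator that depends smoothly on $s$. Thus the implicit function theorem gives a chart for $\cZ$ in which $s$ is a boundary defining function. By unique continuation, the map that records $(t,s)$ and the restriction of $u$ to a small disk around $\infty$ is an injective immersion on each chart. So these charts are compatible with one another and with the usual smooth structure for $s>0$. The action of $\C^*$ is smooth, free, and proper. This proves the first assertion.

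We apply the same argument to linear operators. Consider a family of real linear Cauchy-Riemann operators on one of the bundles $u^*E$ or $u^*H^j$, acting on sections that are real along $\partial\Sigma_s$. Assume that on the neck the operators are the standard $\bar\partial$ in the trivializations chosen above. Near a point with $s=0$, condition~\eqref{eq:bc} turns them into a continuous Fredholm family on $\Delta$. Make this family surjective by adding a finite dimensional space of forms supported in the interior of $\Delta$. By~\eqref{eq:laurent}, restriction to $\Delta$ identifies the resulting kernels on $\Sigma_s$ and on $\Delta$ for every small $s\ge0$. Hence the index bundles for $s>0$ and $s=0$ fit together to a virtual bundle on $\M$, and a homotopy through such families induces an isomorphism of virtual bundles.

By our choices, the assumption on the neck holds for $\bar\partial$ on $u^*H^j$, for both operators on $u^*E$ used in~\eqref{eq:I}, and for their convex combinations. So $\cI$, $V_j$, and~\eqref{eq:I} extend over $\M$. The isomorphisms of Lemma~\ref{lm:rank1} are continuous at $s=0$, because the mean of~\eqref{eq:laurent} over $\partial\Sigma_s$ is $a_0=\hat u_0$.

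The boundary condition $\R^{n+2}$ for $u^*E$ equals $TL\oplus\R^2$. Thus $\cI-V_0-V_2$ is the index of $D_u$ with boundary condition $TL$. The function $s$ is a submersion on $\cZ$, by the above for $s=0$ and by rescaling for $s>0$. It follows that
\begin{equation}\label{eq:TM}
T\M+\R^2\simeq\R+TP+\cI-V_0-V_2-ev^*\nu,
\end{equation}
where $\R$ is the direction of $s$. Now~\eqref{eq:I}, Lemma~\ref{lm:rank1}, and the trivializations fixed on $C$, give a framing of $\M$.

It remains to compare~\eqref{eq:TM} along $\N(T)$ with~\eqref{eq:TN} for $B=T$. In~\eqref{eq:TN}, the point $u(0)$ is matched with a variable point of $L_t$. Eliminating this variable cancels the summand $TL$ of $TB=TP+TL$ against the real part of $f^*TX$, which is the term $\R^n$ in~\eqref{eq:TN}. We framed $TL$ by precisely this identification. So~\eqref{eq:TM} restricts to~\eqref{eq:TN} plus the normal direction of the boundary, and the second assertion follows.
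\end{proof}

Lemmas~\ref{lm:compact} and~\ref{lm:collar} show that $\N(T)$ is a framed boundary. This proves Proposition~\ref{prop:bound}.\qed

\section{Families of Lagrangian spheres}\label{sec:fam}

\subsection{Conjugation}

Let $\St=\{(x,1)/\sqrt2\mid x\in S^n\}\subset\Xt$. Denote by $\kappa$ complex conjugation on $X$ and on $\Xt$. It fixes $S$ and $\St$ pointwise and takes Lagrangians to Lagrangians. Define
\[
q:\Xt\longrightarrow S^{n+1},\qquad q(z)=\sqrt2\,(\operatorname{Im}z_0,\ldots,\operatorname{Im}z_n,\operatorname{Re}z_{n+1}).
\]

\begin{lm}\label{lm:conj}\leavevmode
\begin{enumerate}
\item For $d<2n$, the map $q$ induces an isomorphism $\Ofr_d(\Xt,\St)\simeq\Ofr_d(S^{n+1},pt)$. Moreover, $\kappa$ covers a based self-map of $S^{n+1}$ of degree $-1$.
\item Complex conjugation acts by $-1$ on the homotopy groups of $U/O$.
\end{enumerate}
\end{lm}

\begin{proof}
The real and imaginary parts of $\sqrt2\,(z_0,\ldots,z_n,iz_{n+1})$ identify $\Xt$ with the manifold of orthonormal pairs in $\R^{n+2}$. The map $q$ takes a pair to its second vector, and $\St$ is a fiber of $q$. So $\Xt/\St$ has one cell of dimension $n+1$, on which $q$ has degree $\pm1$, and one cell of dimension $2n+1$. On $S^{n+1}$, conjugation changes the sign of $n+1$ coordinates, and $n$ is even. This proves~(1).

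By Bott periodicity, $\pi_i(U/O)$ has order at most $2$ unless $i\equiv1\pmod 4$. In that case it is infinite cyclic and rationally isomorphic to $\pi_i(U)$, on which conjugation acts by $(-1)^{(i+1)/2}=-1$. This proves~(2).
\end{proof}

\subsection{Doubling}

Conjugation acts on $\cL$ fixing the base point. For $\alpha\in\pi_{k+1}(\cL)$, set $\alpha':=\alpha\cdot\kappa_*\alpha$. Let $T'$ be the total space of a smooth family representing $\alpha'$.

\begin{lm}\label{lm:double}
We have $T'\simeq(S^{k+1}\times S^n)\#\,2\sigma(\alpha)$. There is a lift $\ft':T'\to\Xt$ such that the Gauss map is null-homotopic and $q\circ\ft'$ is stably null-homotopic.
\end{lm}

\begin{proof}
Composing Lagrangian embeddings with $\kappa$ commutes with reparameterization and fixes the embedding of $S$. So $\alpha$ and $\kappa_*\alpha$ have the same image in $\pi_k\Diff^+(S^n)$. Since $\pi_kSO(n+1)$ has order at most $2$, the clutching map of $T'$ lies in $\pi_k\Diff_\partial(D^n)$. The first claim follows.

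Let $T$ be the total space of a family representing $\alpha$, with $S$ the fiber over the base point. Since $f^*TX\simeq TL\otimes\C$ and $c_1(X)=n\,c_1(H)$, the class $f^*c_1(H)$ is torsion. The group $H^2(T,S;\Z)$ is torsion free and injects into $H^2(T;\Z)$. Hence $f$ has a lift $\ft:(T,S)\to(\Xt,\St)$. By the properties of~\eqref{eq:triv}, its Gauss map $\gamma$ is constant on $S$, and so is $q\circ\ft$.

Trivializing the family over a disk identifies $T/S$ with the suspension
\[
\Sigma^{k+1}(S^n_+)\simeq S^{k+1}\vee S^{n+k+1}.
\]
The identification is unique up to homotopy, because every orientation preserving diffeomorphism of $S^n$ is homotopic to the identity. Let $\ft'$ be the concatenation of $\ft$ and $\kappa\circ\ft$. As a map from this suspension, its Gauss map is the sum of $\gamma$ and the complex conjugate of $\gamma$. This sum vanishes by Lemma~\ref{lm:conj}(2). Likewise, $q\circ\ft'$ is the sum of $q\circ\ft$ and $q\circ\kappa\circ\ft$, which vanishes stably by Lemma~\ref{lm:conj}(1).
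\end{proof}

\subsection{Proof of Theorem~\ref{thm:mon}}

\begin{proof}
Take $T'$ and $\ft'$ as in Lemma~\ref{lm:double}, and put $d=n+k+1$. Since $d+2<2n$ and $X$ is homogeneous, a general translate of a conic misses the image of $T'$. Use this conic to define $\Psi$. Frame $T'$ as in Proposition~\ref{prop:bound}, so that $\Psi[T',\ft']=0$.

Since $q\circ\ft'$ is stably null-homotopic, Lemma~\ref{lm:conj}(1) shows that $[T',\ft']$ comes from
\[
\Ofr_d(\St)=\Ofr_d\cdot[pt]\;\oplus\;\Ofr_{k+1}\cdot[\St],
\]
where $\St$ has the bounding framing. Its first component is $[T']$. As $\Ofr_1\simeq\Ofr_2\simeq\Z/2$, we get
\[
2[T',\ft']=2[T']\cdot[pt].
\]
Applying $\Psi$ and using Proposition~\ref{prop:psi} gives $4[T']=0$.

The framing of $T'$ is the connected sum of a framing of the homotopy sphere $2\sigma(\alpha)$ and a framing of $S^{k+1}\times S^n$. The latter differs from a product framing only on the top cell. So its class in $\coker J_d$ is a multiple of an element of $\Ofr_{k+1}$ and has order at most $2$. Therefore $8\sigma(\alpha)$ vanishes in $\coker J_d$, which means that $8\sigma(\alpha)\in bP_{d+1}$.
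\end{proof}

\section{Dehn twists}\label{sec:twist}

\subsection{Construction}

Let $\tau$ be the standard Dehn twist of $T^*S^n$. It is a compactly supported symplectomorphism that acts on the zero section by the antipodal map $A$. Regard $\psi\in\Diff_\partial(D^n)$ as a diffeomorphism of $S^n$ supported in a small disk, and let $\hat\psi$ be its cotangent lift. Following~\cite{DE}, we compare $\tau$ with the twist along the reparameterized sphere by setting
\[
\delta(\psi):=\hat\psi\,\tau\,\hat\psi^{-1}\tau^{-1}.
\]
This is a compactly supported symplectomorphism. Conjugating by a fiberwise dilation, we may place its support, or the supports of any compact family of such maps, in a Weinstein neighborhood of $S\subset X$. Extending by the identity, we view $\delta(\psi)$ as an element of $\Symp(X)$.

\begin{lm}\label{lm:restrict}
Let $\psi$ represent a class in $\pi_k\Diff_\partial(D^n)$. Then $\delta(\psi)$ preserves $S$ with its orientation, and $\Gamma(\delta(\psi)|_S)=2\,\Gamma(\psi)$.
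\end{lm}

\begin{proof}
The restriction to $S$ is $\psi\circ(A\psi^{-1}A^{-1})$. Since $n$ is even, $A$ reverses orientation. Hence $\Gamma(A\psi^{-1}A^{-1})=\Gamma(\psi)$.
\end{proof}

\subsection{Smooth isotopy}

For $n$ even, $\pi_nSO(n)$ is a finite $2$-group~\cite{Kervaire}. Denote its order by $e$.

\begin{lm}\label{lm:smooth}
For any $\psi\in\Diff_\partial(D^n)$, the map $\delta(\psi^e)$ is isotopic to the identity through compactly supported diffeomorphisms of $T^*S^n$.
\end{lm}

\begin{proof}
Let $\mathcal{D}$ be the group of diffeomorphisms of $T^*D^n=D^n\times\R^n$ that are the identity over a neighborhood of $\partial D^n$. Then $\hat\psi\in\mathcal{D}$. Since $n\ge4$, an embedding $D^n\to D^n\times\R^n$ that is standard near the boundary is isotopic to the standard one relative to the boundary~\cite{Haefliger}. By isotopy extension, $\hat\psi$ is isotopic in $\mathcal{D}$ to a map that fixes the zero section pointwise. Conjugation by fiberwise dilations deforms this map in $\mathcal{D}$ to its linearization $(x,v)\mapsto(x,g(x)v)$. The map $g$ represents a class in $\pi_nSO(n)$, so $\hat\psi^e$ is isotopic in $\mathcal{D}$ to the identity.

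Extend such an isotopy by the identity to an isotopy $\{h_r\}_{r\in[0,1]}$ of $T^*S^n$. The maps $h_r\tau h_r^{-1}\tau^{-1}$ join $\delta(\psi^e)$ to the identity. They are supported in the union of the sets $h_r(\operatorname{supp}\tau)$, which is compact.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:pi0} and~\ref{thm:pi1}}

\begin{proof}[Proof of Theorem~\ref{thm:pi0}]
Let $G\subset\Symp(X)$ be the group of symplectomorphisms that preserve $S$ with its orientation and are smoothly isotopic to the identity. Define a homomorphism
\[
R:G\longrightarrow(\Theta_{n+1}/bP_{n+2})\otimes\Z[1/2]\simeq\coker J_{n+1}\otimes\Z[1/2],\qquad R(\phi)=\Gamma(\phi|_S).
\]
Suppose $\phi\in G$ is joined to the identity by symplectomorphisms $\phi_t$. Then $\phi_t(S)$ is a loop $\alpha$ in $\cL$ with $\sigma(\alpha)=\pm\Gamma(\phi|_S)$. Theorem~\ref{thm:mon} gives $R(\phi)=0$. Thus $R$ descends to the image of $G$ in $K_n$.

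Choose the dilation so that the isotopy of Lemma~\ref{lm:smooth} is supported in the Weinstein neighborhood. Then $\delta(\psi^e)\in G$, and Lemma~\ref{lm:restrict} gives $R(\delta(\psi^e))=2e\,\Gamma(\psi)$. Since $\Gamma$ is surjective and $2e$ is a power of $2$, the homomorphism $R$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pi1}]
Choose a loop $\psi$ in $\Diff_\partial(D^n)$ such that $\Gamma(\psi)\in\Theta_{n+2}$ has order $p$. Then $\delta(\psi)$ is a loop in $\Ham(X)$. Suppose its $m$th multiple is null-homotopic. Applying a null-homotopy to $S$ produces $\alpha\in\pi_2(\cL)$, and Lemma~\ref{lm:restrict} gives $\sigma(\alpha)=\pm2m\,\Gamma(\psi)$. Since $bP_{n+3}=0$, Theorem~\ref{thm:mon} yields $16m\,\Gamma(\psi)=0$. Hence $p$ divides $m$. In particular, the order of $\delta(\psi)$ does not divide $4$, so it is not in the image of $\pi_1PSO(n+2)$.
\end{proof}

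\end{document}
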